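\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Mutually catalytic branching in the plane.\\ Clusters, interface and collision measure}
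\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in two dimensions the populations of the mutually catalytic branching model occupy disjoint open regions, separated by a fractal interface. For the infinite rate process on $\Z^2$, the largest disc of a single type around a site has radius of exact order $\sqrt t$, and the probability that two neighbours differ in type decays polynomially. For every branching rate, finite or infinite, the interface of every diffusive scaling limit has positive codimension. In particular, the interface of the planar process of Dawson, Etheridge, Fleischmann, Mytnik, Perkins and Xiong is Lebesgue null, and away from it the densities are smooth solutions of the heat equation. For this process with rate $\gamma$, we also show that the collision measure at a fixed time has dimension exactly $2-\gamma/4$.
\end{abstract}

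\section{Introduction and main results}
\subsection{Background and Motivation}
On $\Z^2$, the mutually catalytic branching model of Dawson and Perkins \cite{DP98} is the system
\begin{equation}\label{E1.1}
dX_{i,t}(k)=\CA X_{i,t}(k)\,dt+\big(\gamma X_{1,t}(k)X_{2,t}(k)\big)^{1/2}\,dW_{i,t}(k),\qquad k\in\Z^2,\ i=1,2.
\end{equation}
The operator $\CA$ is half the discrete Laplacian, $\gamma>0$ is the branching rate, and the $W_i(k)$ are independent Brownian motions. Because the migration is recurrent, the two types segregate locally as $t\to\infty$.

Klenke and Mytnik \cite{KM2} constructed the limit $\gamma\to\infty$, the infinite rate mutually catalytic branching process (IMUB), in which each site carries at most one type. Their motive, as explained in \cite{KM3}, was to understand quantitatively how the clusters grow. Subsequent work on clusters and interfaces has concentrated on dimension one, largely for the symbiotic model of \cite{EF04} with negatively correlated noises; see \cite{KO10,BDE11,BHO16,HOV18}. D\"oring and Mytnik \cite{DM12} interpreted the IMUB as a voter model in which opinions have a strength.

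Dimension two is special, since there \eqref{E1.1} is invariant under diffusive scaling. For small $\gamma$, Dawson, Etheridge, Fleischmann, Mytnik, Perkins and Xiong \cite{DEF1} obtained a measure-valued scaling limit on $\R^2$; see also \cite{DEF2,DFM03}. They proved that at a fixed time it has densities whose product vanishes almost everywhere. This leaves open whether there are any regions of a single type, as both populations could still charge every open set. The relevant object is the \emph{interface}, the intersection of the closed supports. Among the open questions in \cite{DEF1} are whether the interface is Lebesgue null, with smooth densities away from it, and what its Hausdorff dimension is.

We answer the first question affirmatively, and we show that the codimension of the interface is of exact order $\gamma$. We also compute the dimension of the natural measure on the interface. Our main estimate is proved on the lattice and is uniform as $\gamma\to\infty$. Hence it also gives the size of the clusters of the planar IMUB.

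\subsection{Notation}\label{S1.2}
We work on the lattices $\Z_h=h\Z^2$, $h>0$. For functions on $\Z_h$, let
\[
\la f,g\ra=h^2\sum_k f(k)g(k),\qquad f*g(k)=\la f(k-\cdot),g\ra,\qquad
\CA f(k)=\frac1{2h^2}\sum_{|l-k|=h}\big(f(l)-f(k)\big).
\]
Let $\cS_t=e^{t\CA}$, and define $p_t$ by $\cS_tf=p_t*f$. On $\R^2$, the same symbols denote the Brownian semigroup and its density. (A diffusion constant $\sigma^2$ is removed by a time change, which replaces $\gamma$ by $\gamma/\sigma^2$.) We also use the kernels
\[
\phi_\ell(k)=\ell^{-1}e^{-|k|/\sqrt\ell},\qquad \ell>0.
\]
The standard estimates on $p_t$ that we need are listed in Appendix~A. We write $B(x,r)$ for the open disc and $Q_r(t,x)=(t-r^2,t+r^2)\times B(x,r)$. The letters $c,C$ denote positive constants that may change from line to line. They never depend on $h$, and they are universal unless we say otherwise.

The process with mesh $h$ and rate $\gamma<\infty$ solves
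\begin{equation}\label{E1.2}
dX_{i,t}(k)=\CA X_{i,t}(k)\,dt+h^{-1}\big(\gamma X_{1,t}(k)X_{2,t}(k)\big)^{1/2}\,dW_{i,t}(k),\qquad k\in\Z_h .
\end{equation}
We abbreviate $u_t=X_{1,t}$, $v_t=X_{2,t}$ and $n_t=u_t+v_t$. If $X$ solves \eqref{E1.2}, then so does $\lambda X$ for $\lambda>0$ (\emph{homogeneity}), and $X_{\ell t}(\sqrt\ell\,k)$ solves it with mesh $h/\sqrt\ell$ and the same rate (\emph{scaling}).

We use the following published results.

\emph{Finite rate} \cite[Section 2]{DP98}. Call a state $(u,v)$ tempered if $\la u+v,\phi_\ell\ra<\infty$ for all $\ell$. For each tempered initial state, \eqref{E1.2} has a nonnegative weak solution with continuous paths in the tempered states. It is unique in law and Markov. For exponentially decaying $f$, the processes $\la X_{i,s},\cS_{T-s}f\ra$, $s\le T$, are $L^2$-martingales, with the covariations given by \eqref{E1.2}. In particular,
\begin{equation}\label{E1.3}
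\E[X_{i,t}(k)]=\cS_tX_{i,0}(k),\qquad \E[u_t(k)v_t(l)]=\cS_tu_0(k)\,\cS_tv_0(l).
\end{equation}
If $X_0$ is bounded, then all moments of $X_t(k)$ are bounded, uniformly in $k$ and locally uniformly in $t$, for fixed $h$ and $\gamma$.

\emph{Infinite rate} \cite[Theorems 1.1 and 1.5]{KM2}. Let $E=[0,\infty)^2\setminus(0,\infty)^2$. If $X_0$ is bounded and $E$-valued, then as $\gamma\to\infty$ the solutions converge in law to the IMUB, whose coordinates are c\`adl\`ag and $E$-valued. The convergence is in the Meyer--Zheng topology \cite{MZ84}, which is that of convergence in Lebesgue measure on bounded time intervals.

\emph{The planar process} \cite[Theorem 11]{DEF1}. Let
\[
c_{\rm rw}=\sup_{t>0,\,k}\,t\,p_t(k)\in[1/(2\pi),\infty),\qquad \gamma_*=\big(3\sqrt6\,\pi\,c_{\rm rw}\big)^{-1}<1 .
\]
These constants do not depend on $h$. Let $0<\gamma<\gamma_*$, and let $\mu_1,\mu_2$ be nonzero finite measures on $\R^2$ with $\iint\log^+(1/|x-y|)\,\mu_1(dx)\mu_2(dy)<\infty$. Start \eqref{E1.2} from $X_{i,0}(k)=h^{-2}\mu_i(k+[0,h)^2)$. As $h\to0$, the pair of measures $h^2\sum_kX_{i,t}(k)\delta_k$, $i=1,2$, converges in law, as a continuous finite measure-valued process. We call the limit, again denoted by $X$, the \emph{planar process}. For test functions $f$,
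\begin{equation}\label{E1.4}
\la X_{i,t},f\ra-\la\mu_i,f\ra-\int_0^t\la X_{i,s},\tfrac12\Delta f\ra\,ds,\qquad i=1,2,
\end{equation}
are orthogonal continuous martingales with square variation $\gamma\int_{[0,t]\times\R^2}f^2\,dL$. The collision local time $L$ is the limit in probability of the measures $\big(\ve^{-1}\int_0^\ve\cS_aX_{1,t}(x)\,\cS_aX_{2,t}(x)\,da\big)\,dt\,dx$ as $\ve\downarrow0$.

\subsection{Main Results}
In the theorems below, $\delta>0$ is one universal constant.

\subsubsection*{Clusters of the infinite rate process}
A site $k$ is of type $i$ at time $t$ if $X_{i,t}(k)>0$. Let $\varrho_t$ be the supremum of all $r\geq0$ such that all sites in $B(0,r)$ are of one and the same type at time $t$.

\begin{theorem}\label{T1}
Let $X$ be the IMUB on $\Z^2$, and assume that $M^{-1}\le n_0\le M$ for some $M<\infty$.

\textbf{(a)} There is a constant $C(M)$ such that, for all $k\in\Z^2$ and $1\le r\le\sqrt t$,
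\[
\P\big[\text{all points of }Q_r(t,k)\cap(\R\times\Z^2)\text{ are of the same type}\big]\ge1-C(M)\,(r/\sqrt t)^{\delta}.
\]

\textbf{(b)} If in addition $\liminf_{r\to\infty}r^{-2}\sum_{|k|\le r}X_{i,0}(k)>0$ for $i=1,2$, then
\[
\lim_{R\to\infty}\liminf_{t\to\infty}\P\big[R^{-1}\sqrt t\le\varrho_t\le R\sqrt t\,\big]=1 .
\]
\end{theorem}

In particular, two neighbours differ in type with probability $O(t^{-\delta/2})$. The planar voter model behaves quite differently. There, starting from independent opinions, this probability is of order $1/\log t$, and clusters form on the scales $t^{a/2}$ with a random $a<1$; see \cite{CG86}.

\subsubsection*{The interface}
Let $h_m\to0$ and $\gamma_m\in[\gamma,\infty]$, where $\gamma>0$. Let $X^m$ have mesh $h_m$, rate $\gamma_m$ and a bounded initial state, which is $E$-valued if $\gamma_m=\infty$. Assume that $\sup_m\la n_0^m,\phi_\ell\ra<\infty$ for every $\ell$, and that $h_m^2\sum_kn^m_0(k)\delta_k$ converges vaguely to a nonzero measure. The measures
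\[
\Xi_i^m(dt,dx)=h_m^2\sum_kX^m_{i,t}(k)\,dt\,\delta_k(dx),\qquad i=1,2,
\]
on $(0,\infty)\times\R^2$ have locally bounded means, so they are tight in the vague topology. We call any limit point $(\Xi_1,\Xi_2)$ in law a \emph{scaling limit with rate at least $\gamma$}. We do not need to know whether it is unique. Define
\[
G_i=\supp\Xi_i,\qquad I=G_1\cap G_2,\qquad I_t=\{x:(t,x)\in I\}.
\]
Let $\dim$ denote Hausdorff dimension, and let $\dim_P$ denote Hausdorff dimension for the metric $|t-s|^{1/2}+|x-y|$. In this metric, space-time has dimension $4$.

\begin{theorem}\label{T2}
For every scaling limit with rate at least $\gamma$, almost surely $G_1\cup G_2=(0,\infty)\times\R^2$ and
\[
\dim_P I\le4-\delta(\gamma\wedge1).
\]
For each $t>0$, almost surely $\dim I_t\le2-\delta(\gamma\wedge1)$.
\end{theorem}

The planar process gives such a scaling limit, with $\Xi_i=dt\,X_{i,t}(dx)$. By continuity of its paths, $G_i$ is then the closure of $\bigcup_{t>0}\{t\}\times\supp X_{i,t}$ in $(0,\infty)\times\R^2$.

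\begin{corollary}\label{C3}
For the planar process, the following holds almost surely. The interface $I$ is Lebesgue null and equals the support of $L$ in $(0,\infty)\times\R^2$. Off $I$, the measures $\Xi_1$ and $\Xi_2$ have smooth densities that solve the heat equation.
\end{corollary}

\subsubsection*{The collision measure}
\begin{theorem}\label{T4}
Let $X$ be the planar process, let $\mu_1$ and $\mu_2$ have bounded densities, and fix $t>0$. As $\ve\downarrow0$, the measures $\cS_\ve X_{1,t}(x)\,\cS_\ve X_{2,t}(x)\,dx$ converge vaguely in probability to a measure $K$ on $I_t$ with mean $\cS_t\mu_1(x)\,\cS_t\mu_2(x)\,dx$. Almost surely,
\begin{equation}\label{E1.5}
\lim_{r\downarrow0}\frac{\log K(B(x,r))}{\log r}=2-\frac\gamma4\qquad\text{for $K$-almost all }x.
\end{equation}
Consequently, almost surely on the event $\{K\ne0\}$, which has positive probability,
\[
2-\gamma/4\;\le\;\dim I_t\;\le\;2-\delta\gamma .
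\]
\end{theorem}

We do not determine the exact value of $\dim I_t$, and we make no attempt to optimize $\delta$.

\subsection{Organization of the paper}
In Section~\ref{S2}, we show that the types lose a fixed fraction of their overlap on every scale, uniformly for large rates. Moment bounds that are uniform in $h$ are available to us only for small rates. We transfer their consequences to larger rates by applying Mytnik's self-duality \cite{Myt98} to two processes with different rates. Comparing interacting diffusions by interpolation between their generators goes back to \cite{CFG96}.

In Section~\ref{S3}, we deduce that in a small block one type is polynomially rarer than the other. In Section~\ref{S4}, we show that a sufficiently rare type is eliminated locally. This is a compact support property in the spirit of \cite{MP92,Kry97}. The additional difficulty here is that the rare type perturbs its own catalyst. Theorems~\ref{T1} and \ref{T2} and Corollary~\ref{C3} are proved in Section~\ref{S5}, and Theorem~\ref{T4} in Section~\ref{S6}. In Sections~\ref{S2}--\ref{S4}, the rate is finite.

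\section{Moment bounds and comparison of branching rates}\label{S2}
\subsection{Block averages}
For $T>0$, $k\in\Z_h$ and $s\le T$, let
\begin{equation}\label{E2.1}
(U_s,V_s)=\cS_{T-s}X_s(k),\qquad N_s=U_s+V_s,\qquad A_s=\gamma\int_0^s\la u_tv_t,p_{T-t}(k-\cdot)^2\ra\,dt .
\end{equation}
The martingales $U$ and $V$ are orthogonal, and both have square variation $A$. Hence, as in \cite{DP98}, the pair $(U,V)$ is a planar Brownian motion run with the clock $A$, and it stays in $[0,\infty)^2$.

\begin{lemma}\label{L2.1}
If $N_0>0$, then $\P[\inf_sN_s\le\lambda N_0]\le2\lambda$ for all $\lambda>0$. Furthermore, $\E[A_T^{3/4}]\le CN_0^{3/2}$.
\end{lemma}
\begin{proof}
The function $(U+V)/(U^2+V^2)$ is harmonic off the origin, and on the quadrant it lies between $1/N$ and $2/N$. The first claim follows by optional stopping. The clock $A_T$ is at most the Brownian exit time from the quadrant, which has finite moments of all orders less than $1$ (see \cite{Bur77}). Brownian scaling gives the second claim.
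\end{proof}

\subsection{Fourth moments for small rates}
Fourth moment bounds for small rates were obtained in \cite{DEF1} from a moment dual. We give a direct argument, which also yields the self-normalized bound needed in Section~\ref{S6}. By \eqref{A4}, we can fix $\eta\in(0,1)$ such that $\la p_s,e^{2\eta|\cdot|}\ra\le3/2$ for all $s\le3$ and $h\le1$.

\begin{lemma}\label{L2.2}
Let $\gamma\le\gamma_*$, $h\le1$, $u_0,v_0\le1$, $k,l\in\Z_h$ and $a>0$.

\textbf{(a)} If $t+a\le3$, then $\E\big[u_t(k)v_t(k)\,\cS_an_t(l)^2\big]\le Ca^{-1/2}$.

\textbf{(b)} Let $t_0\ge0$ and $\Gamma=\sup_{t_0\le s\le t_0+1}\la n_s,e^{-\eta|\cdot|}\ra$. If $t\ge t_0+1$ and $t+a\le t_0+3$, then (with $0/0=0$)
\[
\E\big[\Gamma^{-2}\,u_t(k)v_t(k)\,\cS_an_t(l)^2\big]\le Ca^{-1/2}e^{2\eta(|k|\vee|l|)} .
\]
\end{lemma}
\begin{proof}
We start with (b). Fix $\ve>0$. For $t>t_0$ and $t+a\le t_0+3$, define
\[
\Theta_t=\Big(\ve+\sup_{t_0\le s\le t\wedge(t_0+1)}\la n_s,e^{-\eta|\cdot|}\ra\Big)^{-2},\qquad
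F_t(a;k,l)=\E\big[\Theta_t\,u_t(k)v_t(k)\,\cS_an_t(l)^2\big],
\]
and $q(t)=((t-t_0)\wedge1)^2$. Let $D$ be the supremum of $q(t)\,a^{1/2}e^{-2\eta(|k|\vee|l|)}F_t(a;k,l)$ over all these $t,a$ and all $k,l$. For fixed $h$ and $\ve$, it is finite.

Write $b=t-s$ and consider
\begin{equation}\label{E2.2}
\Phi_s=\cS_bu_s(k)\,\cS_bv_s(k)\,\cS_{a+b}n_s(l)^2,\qquad s\le t.
\end{equation}
By It\^o's formula, $\Phi$ is a submartingale with drift
\[
2\gamma\,\cS_bu_s(k)\cS_bv_s(k)\,\la u_sv_s,p_{a+b}(l-\cdot)^2\ra
+2\gamma\,\cS_bn_s(k)\cS_{a+b}n_s(l)\,\la u_sv_s,p_b(k-\cdot)p_{a+b}(l-\cdot)\ra .
\]
We start at time $\sigma=t_0+\min\{1,\frac9{10}(t-t_0)\}$. Note that $\Theta$ is adapted and nonincreasing, and that $4\,\cS_bu\,\cS_bv\le(\cS_bn)^2$. With the Cauchy--Schwarz inequality, we get
\begin{equation}\label{E2.3}
\begin{aligned}
F_t(a;k,l)\le{}&\E[\Theta_\sigma\Phi_\sigma]+\frac\gamma2\int_0^{t-\sigma}\big\la p_{a+b}(l-\cdot)^2,F_{t-b}(b;\cdot,k)\big\ra\,db\\
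&+2\gamma\int_0^{t-\sigma}\Big\la p_b(k-\cdot)p_{a+b}(l-\cdot),\sqrt{F_{t-b}(b;\cdot,k)F_{t-b}(a+b;\cdot,l)}\Big\ra\,db .
\end{aligned}
\end{equation}
Since $t-\sigma\ge(t-t_0)/10$, \eqref{A1} gives $\Theta_\sigma\,\cS_{a+t-\sigma}n_\sigma(l)^2\le Ce^{2\eta|l|}/q(t)$. By \eqref{E1.3}, the same bound holds for $\E[\Theta_\sigma\Phi_\sigma]$.

In both integrals, we bound one factor $p_{a+b}$ by $c_{\rm rw}/(a+b)$, and we bound $F$ by means of $D$. Summing the exponential weights against the remaining kernel gives at most $\frac32e^{2\eta(|k|\vee|l|)}$. Furthermore, $q(t)/q(t-b)\le5/4$ and $\int_0^\infty(a+b)^{-1}b^{-1/2}\,db=\pi a^{-1/2}$. Hence
\[
D\le C+\tfrac52\cdot\tfrac32\cdot\tfrac54\,\pi c_{\rm rw}\gamma\,D\le C+\tfrac23D .
\]
Thus $D\le C$, and (b) follows by letting $\ve\downarrow0$. For (a), repeat the argument with $\Theta\equiv1$, $q\equiv1$, $\eta=0$ and $\sigma=t_0=0$, and use $\Phi_0\le4$.
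\end{proof}

\subsection{Comparison via duality}
For $x=(u,v)$ and $y=(\tilde u,\tilde v)$, let
\[
\zeta(x,y)=\la u+v,\tilde u+\tilde v\ra-\mathrm i\,\la u-v,\tilde u-\tilde v\ra .
\]
The duality function of \cite{Myt98} is $e^{-\zeta}$. We use $g(\zeta)=(1+\zeta)^{1/2}$ instead. The reason is that $|\arg(1+\zeta)|\le\pi/4$ and $\cos(3\pi/8)>1/3$, so that
\begin{equation}\label{E2.4}
\Re g''(\zeta)\le-\tfrac1{12}\,|1+\zeta|^{-3/2}<0 .
\end{equation}

\begin{lemma}\label{L2.3}
Let $X$ have rate $\gamma$ and a tempered initial state $x$. Let $Y=(\tilde u,\tilde v)$ have the same mesh, rate $\gamma'\le\gamma$, and an initial state $y$ that decays faster than any exponential. Then, for all $t\ge0$,
\[
\E[\Re g(\zeta(X_t,y))]\le\E[\Re g(\zeta(x,Y_t))].
\]
\end{lemma}
\begin{proof}
Take $X$ and $Y$ independent, and let $f(s,r)=\E[\Re g(\zeta(X_s,Y_r))]$. For a fixed state $(\tilde u,\tilde v)$, the complex bilinear square variation of $\zeta(X_s,(\tilde u,\tilde v))$ grows at the rate
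\[
2\gamma\,\la u_sv_s,(\tilde u+\tilde v)^2-(\tilde u-\tilde v)^2\ra=8\gamma\,\la u_sv_s,\tilde u\tilde v\ra .
\]
The functions $g'$ and $g''$ are bounded on the right half plane. Hence, by \eqref{E1.3}, the stochastic integrals in It\^o's formula are martingales. With $\zeta=\zeta(X_s,Y_r)$, we get
\[
\partial_sf(s,r)=\Re\E\big[g'(\zeta)\,\zeta(\CA X_s,Y_r)+4\gamma\,g''(\zeta)\la u_sv_s,\tilde u_r\tilde v_r\ra\big].
\]
As $\CA$ is symmetric, $\partial_rf$ is given by the same expression with $\gamma'$ in place of $\gamma$. By independence and \eqref{E1.3}, both derivatives are locally bounded. So $f$ is continuous, and \cite[Lemma 4.4.10]{EK86} gives $f(t,0)-f(0,t)=\int_0^t(\partial_sf-\partial_rf)(s,t-s)\,ds$ for almost all $t$. The integrand is nonpositive by \eqref{E2.4}. By continuity, the claim holds for all $t$.
\end{proof}

From here to the end of Section~\ref{S4}, we fix $\gamma_0\in(0,1]$ and assume that $\gamma\ge\gamma_0$. We measure the overlap of the types by
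\[
\Psi(U,V)=\frac{UV}{U+V},\qquad \Psi(0,0)=0.
\]
The next estimate drives both Section~\ref{S3} and Section~\ref{S4}.

\begin{proposition}\label{P2.4}
For each $\ve>0$, there is $c_\ve\in(0,1)$, depending only on $\ve$, with the following property. Let $X_0\ne0$ be tempered, $\ell\ge h^2$ and $k\in\Z_h$. Put $(U,V)=\cS_\ell X_0(k)$ and $(\bar u,\bar v)=\phi_\ell*X_0(k)$. Then
\[
\E\big[\Psi\big(\cS_{\ell/2}X_{\ell/2}(k)\big)\big]\le\Psi(U,V)-c_\ve\gamma_0\,\frac{(U-\ve\bar u)^+\,(V-\ve\bar v)^+}{\bar u+\bar v}.
\]
\end{proposition}
\begin{proof}
By scaling and homogeneity, we may assume that $\ell=1$, $h\le1$, $k=0$ and $\bar u+\bar v=1$. We use \eqref{E2.1} with $T=1$.

\textbf{Step 1 (Reduction to a small rate).} By Lemma~\ref{L2.1}, $N$ does not hit zero. We have $\Delta\Psi=-2(U^2+V^2)/N^3\le-1/N\le-(1+N)^{-3/2}$, and $\nabla\Psi$ is bounded. It\^o's formula gives
\begin{equation}\label{E2.5}
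\E[\Psi(U_{1/2},V_{1/2})]\le\Psi(U,V)-\tfrac12J,\qquad\text{where } J=\E\Big[\int_0^{1/2}(1+N_s)^{-3/2}\,dA_s\Big].
\end{equation}
It also gives $\E[g(N_{1/2})]=g(N_0)-J/4$.

Let $Y=(\tilde u,\tilde v)$ have rate $\gamma'=\gamma_*\gamma_0$ and initial state $y=(\psi,\psi)$, where $\psi=\frac12p_{1/2}$. Then $\zeta(X_{1/2},y)=N_{1/2}$. The process $\zeta_r=\zeta(\cS_{1/2-r}X_0,Y_r)$ is a martingale with $\zeta_0=N_0$ and $\zeta_{1/2}=\zeta(X_0,Y_{1/2})$. We apply It\^o's formula to $g(\zeta_r)$. By Lemma~\ref{L2.3} and \eqref{E2.4}, we obtain
\begin{equation}\label{E2.6}
J\ge\gamma'\int_0^{1/2}\Big\la\cS_{1/2-r}u_0\;\cS_{1/2-r}v_0,\;\E\big[\tilde u_r\tilde v_r\,|1+\zeta_r|^{-3/2}\big]\Big\ra\,dr .
\end{equation}

\textbf{Step 2 (Lower bound for the integrand).} Let $r\le1/4$, $a=1/2-r$ and $|z|\le1$. By \eqref{A6},
\begin{equation}\label{E2.7}
\cS_au_0(z)\,\cS_av_0(z)\ge C_\ve^{-2}\,(U-\ve\bar u)^+(V-\ve\bar v)^+ .
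\end{equation}
By \eqref{E1.3} and \eqref{A2}, $\E[\tilde u_r(z)\tilde v_r(z)]=\cS_r\psi(z)^2\ge c$. Let $\tilde n=\tilde u+\tilde v$. By It\^o's formula, for all $l$,
\begin{multline*}
\E\big[\tilde u_r(z)\tilde v_r(z)\,\cS_a\tilde n_r(l)\big]=\cS_r\psi(z)^2\,p_1(l)\\
+\gamma'\int_0^r\Big\la p_b(z-\cdot)\,p_{a+b}(l-\cdot),\;\E\big[\tilde u_{r-b}(\cdot)\tilde v_{r-b}(\cdot)\,\cS_b\tilde n_{r-b}(z)\big]\Big\ra\,db .
\end{multline*}
Since $\psi\le C$, Lemma~\ref{L2.2}(a) and the Cauchy--Schwarz inequality bound the last expectation by $Cb^{-1/4}$. By \eqref{A1}, the right hand side is therefore at most
\[
Cp_1(l)+C\int_0^rb^{-1/4}p_{a+2b}(z-l)\,db\le C\phi_1(l).
\]
Now $|\zeta_r|\le2\la n_0,\cS_a\tilde n_r\ra$ and $\la n_0,\phi_1\ra=1$. Hence $\E[\tilde u_r(z)\tilde v_r(z)\,|1+\zeta_r|]\le C$. By Jensen's inequality,
\[
\E\big[\tilde u_r(z)\tilde v_r(z)\,|1+\zeta_r|^{-3/2}\big]\ge\frac{\E[\tilde u_r(z)\tilde v_r(z)]^{5/2}}{\E[\tilde u_r(z)\tilde v_r(z)\,|1+\zeta_r|]^{3/2}}\ge c .
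\]
Insert this and \eqref{E2.7} in \eqref{E2.6}, keeping only $r\le1/4$ and $|z|\le1$. The claim then follows from \eqref{E2.5}.
\end{proof}

\section{Polynomial separation of block averages}\label{S3}
Fix $T>0$ and $k\in\Z_h$. For $j\ge0$ with $\ell_j:=2^{-j}T\ge h^2$, let
\[
(U^j,V^j)=\cS_{\ell_j}X_{T-\ell_j}(k),\qquad(\bar u^j,\bar v^j)=\phi_{\ell_j}*X_{T-\ell_j}(k).
\]

\begin{proposition}\label{P3.1}
There is a universal $\alpha\in(0,1)$ such that
\[
\E\Big[\sqrt{\bar u^jV^j}+\sqrt{U^j\bar v^j}\Big]\le C\,(\ell_j/T)^{\alpha\gamma_0}\,\phi_T*n_0(k)
\quad\text{and}\quad
\E[\bar u^j+\bar v^j]\le C\,\phi_T*n_0(k).
\]
\end{proposition}
\begin{proof}
Let $\E_j$ denote the conditional expectation given $\cF_{T-\ell_j}$. By \eqref{A5},
\begin{equation}\label{E3.1}
\E_j[\bar u^{j+1}]\le\tfrac14\bar u^j+C_1U^j,\qquad \E_j[\bar v^{j+1}]\le\tfrac14\bar v^j+C_1V^j .
\end{equation}
Since $U^j$ and $V^j$ are martingales and $p_T\le C\phi_T$, the second claim follows.

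Let $a_j=\E[\sqrt{U^jV^j}]$, and let $b_j$ be the expectation in the first claim. By \eqref{E3.1} and the conditional Cauchy--Schwarz inequality,
\begin{equation}\label{E3.2}
b_{j+1}\le\tfrac12b_j+C_2a_j,\qquad\text{where } C_2=2\sqrt{C_1}\ge1 .
\end{equation}
Define $\ve$ by $2C_2\sqrt{2\ve}=1/4$, and put $\kappa=\ve c_\ve\gamma_0/4$. As $UV=\Psi(U,V)\,(U+V)$, the same inequality gives
\[
\E_j\Big[\sqrt{U^{j+1}V^{j+1}}\Big]\le\Big(\E_j\big[\Psi(U^{j+1},V^{j+1})\big]\,(U^j+V^j)\Big)^{1/2}\le\sqrt{U^jV^j}.
\]
Suppose that $U^j\ge2\ve\bar u^j$ and $V^j\ge2\ve\bar v^j$. Then Proposition~\ref{P2.4} bounds the conditional expectation of $\Psi$ by $(1-2\kappa)\Psi(U^j,V^j)$, so the last estimate improves by the factor $1-\kappa$. Otherwise, we have $\sqrt{U^jV^j}\le\sqrt{2\ve}\,\big(\sqrt{\bar u^jV^j}+\sqrt{U^j\bar v^j}\big)$. Therefore
\[
a_{j+1}\le(1-\kappa)a_j+\kappa\sqrt{2\ve}\,b_j .
\]
With $\omega=\kappa/(2C_2)$, this and \eqref{E3.2} yield
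\[
a_{j+1}+\omega b_{j+1}\le(1-\kappa/2)\,a_j+\tfrac34\,\omega b_j\le(1-\kappa/2)(a_j+\omega b_j).
\]
Hence $a_j\le C(1-\kappa/2)^j\,\phi_T*n_0(k)$. By \eqref{E3.2}, a bound of the same form holds for $b_j$.
\end{proof}

\section{Local extinction of a rare type}\label{S4}
\subsection{Stability of the catalyst}
If one type is rare, then there is little noise, and both types stay close to the heat flow down to a small scale.

\begin{lemma}\label{L4.1}
Let $h\le1$ and $\bar u=\la u_0,\phi_1\ra$. For $a\in[0,1]$, $y>0$ and $i=1,2$,
\[
\P\Big[\sup_{t\le2}\,\sup_k\,e^{-|k|}\big|\cS_aX_{i,t}(k)-\cS_{t+a}X_{i,0}(k)\big|>y\Big]\le C\Big(\frac{\bar u}{(a\vee h^2)\,y}\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
If $\bar u=0$, then there is no noise, so assume that $\bar u>0$. Let $\hat a=a\vee h^2$, $w=\phi_1^2$ and $\Lambda_t=\gamma\int_0^t\la u_sv_s,w\ra\,ds$. By \eqref{A4}, $e^{-Ct}\la u_t,\phi_1\ra$ is a nonnegative supermartingale. Its martingale part stays above $-\bar u$, and its square variation at time $2$ is at least $c\Lambda_2$. The tail of the Brownian hitting time gives
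\begin{equation}\label{E4.1}
\P[\Lambda_2\ge\lambda]\le C\bar u\,\lambda^{-1/2}.
\end{equation}
Let $D_t=\cS_{a/2}(X_{i,t}-\cS_tX_{i,0})$. By It\^o's formula, $\la D_t^2,w\ra$ has drift
\[
\la2D_t\,\CA D_t,w\ra+\gamma\,\la u_tv_t,p_{a/2}^2*w\ra\le C\la D_t^2,w\ra+C\hat a^{-1}\gamma\,\la u_tv_t,w\ra .
\]
Here we used $2D\,\CA D\le\CA(D^2)$, \eqref{A1} and \eqref{A4}. The sums over sites converge in $L^1$ by \eqref{E1.3}. Consequently, $\E[e^{-C\tau}\la D_\tau^2,w\ra]\le C\hat a^{-1}\E[\Lambda_\tau]$ for all stopping times $\tau\le2$.

By the Cauchy--Schwarz inequality and \eqref{A1},
\[
|\cS_{a/2}D_t(k)|^2\le\la D_t^2,w\ra\,\la p_{a/2}(k-\cdot)^2,1/w\ra\le C\hat a^{-1}e^{2|k|}\la D_t^2,w\ra .
\]
By Lenglart's inequality \cite[Lemma I.3.30]{JS87} and \eqref{E4.1}, the probability in question is at most $C\bar u\lambda^{-1/2}+C\lambda(\hat ay)^{-2}$. Choose $\lambda=\bar u\hat ay$, and note that the claim is trivial if $\bar u>\hat ay$.
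\end{proof}

\subsection{One renormalization step}
\begin{definition}
A state $(u,v)$ is \emph{$(R,\ell)$-dilute at $k$ with level $V$} if
\[
V=\cS_\ell v(k)>0,\qquad\phi_\ell*u(k)\le R^{-100}\,V,\qquad\phi_\ell*v(k)\le R\,V .
\]
\end{definition}
For $z=(T,k)$, let
\[
\cN(z;R,\ell)=\big\{(T',k')\in\R\times\Z_h:\;|T'-T|\le R^{-2}\ell,\ |k'-k|\le R^{-2}\sqrt\ell\,\big\}.
\]
The next lemma says that a dilute state becomes much more dilute on a smaller scale.

\begin{lemma}\label{L4.3}
There is $R_*=R_*(\gamma_0)$ such that the following holds for $R\ge R_*$ and $\ell\ge h^2$. Let $X_0$ be $(R,\ell)$-dilute at $k_0$ with level $V$. Put $\ell'=R^{-6}\ell$ and $\cN=\cN((\ell,k_0);R,\ell)$.

\textbf{(a)} If $\ell'\ge h^2$ and $(T',k')\in\cN$, then with probability at least $1-R^{-40}$, the state $X_{T'-\ell'}$ is $(R^2,\ell')$-dilute at $k'$ with level at least $(1-R^{-1/2})V$.

\textbf{(b)} If $\ell'<h^2$, then with probability at least $1-R^{-40}$, we have $u\le R^{-1/2}v$ and $v\ge(1-R^{-1/2})V$ on all of $\cN$.
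\end{lemma}
\begin{proof}
We may assume that $\ell=1$, $k_0=0$ and $V=1$. Let $\rho=R^{-2}$. Throughout, $R$ is large.

\textbf{Step 1 (The catalyst is flat).} By \eqref{A3}, for $s\in[1/2,2]$ and all $k$,
\begin{equation}\label{E4.2}
\cS_su_0(k)\le CR^{-100}e^{|k|},\qquad|\cS_sv_0(k)-1|\le CR\,(|s-1|+|k|)\,e^{|k|}.
\end{equation}
Let $a$ range over $\{\ell'/2,\ell'\}$ in case (a), and let $a=0$ in case (b). Let $\Omega_t\in\cF_t$ be the event that
\[
|\cS_aX_{i,s}(k)-\cS_{s+a}X_{i,0}(k)|\le R^{-1}e^{|k|}\quad\text{for these $a$, all $s\le t$, all $k$ and $i=1,2$}.
\]
In both cases $a\vee h^2\ge R^{-6}/2$. Hence Lemma~\ref{L4.1} gives
\begin{equation}\label{E4.3}
\P[\Omega_2^c]\le CR^{-46}.
\end{equation}
Let $|t-1|\le2\rho$ and $|k|\le2\rho$. By \eqref{E4.2}, on $\Omega_t$ we have
\begin{equation}\label{E4.4}
\cS_au_t(k)\le3/R,\qquad|\cS_av_t(k)-1|\le C/R .
\end{equation}
This proves (b).

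From now on, we are in case (a). On $\Omega_t$, we have $\cS_{\ell'}n_t(l)\le C(1+R|l|)e^{|l|}$ for all $l$. By \eqref{A4}, $\phi_{\ell'}\le C\cS_{\ell'}\phi_{\ell'}$. Since $h\le\sqrt{\ell'}=R^{-3}$, there is a universal $C_3\ge1$ such that, for the same $t$ and $k$,
\begin{equation}\label{E4.5}
\phi_{\ell'}*n_t(k)\le C_3\quad\text{on }\Omega_t .
\end{equation}
We enlarge $C_3$ so that also $\la\phi_{\ell'},\exp(|\cdot|/(2\sqrt{\ell'}))\ra\le C_3$.

\textbf{Step 2 (A heat equation with killing).} Put $\ve=1/(4C_3)$ and $\kappa=\ve c_\ve\gamma_0$. For $0\le j\le j_*:=\lfloor R\rfloor$, let
\[
t_j=T'-\ell'-(j_*-j)\,\ell'/2,\qquad f_j(k)=\E\big[u_{t_j}(k)\,\1_{\Omega_{t_j}}\big].
\]
Note that $|t_j-1|\le2\rho$. Let $j<j_*$ and $|k|\le2\rho$. By the Markov property, Proposition~\ref{P2.4} at scale $\ell'$, \eqref{E4.4} and \eqref{E4.5}, on $\Omega_{t_j}$ we have
\[
\E\big[\Psi\big(\cS_{\ell'/2}X_{t_{j+1}}(k)\big)\,\big|\,\cF_{t_j}\big]\le\cS_{\ell'}u_{t_j}(k)-\kappa\big(\cS_{\ell'}u_{t_j}(k)-\ve\,\phi_{\ell'}*u_{t_j}(k)\big).
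\]
On the smaller event $\Omega_{t_{j+1}}$, \eqref{E4.4} gives $\Psi(\cS_{\ell'/2}X_{t_{j+1}}(k))\ge(1-6/R)\,\cS_{\ell'/2}u_{t_{j+1}}(k)$. For $|k|>2\rho$, we only use that $\cS_{\ell'/2}f_{j+1}(k)\le Ce^{|k|}$, by \eqref{E1.3} and \eqref{E4.2}. Altogether,
\begin{equation}\label{E4.6}
(1-6/R)\,\cS_{\ell'/2}f_{j+1}\le(1-\kappa)\,\cS_{\ell'}f_j+\kappa\ve\,\phi_{\ell'}*f_j+Ce^{|\cdot|}\1_{\{|\cdot|>2\rho\}} .
\end{equation}

\textbf{Step 3 (Exponential decay).} Let $w(k)=\exp(-\beta|k-k'|/\sqrt{\ell'})$ with $\beta\in(0,1/2]$, and let $m_j=\la f_j,w\ra$. By \eqref{A4} and scaling, $e^{-C\beta}w\le\cS_sw\le e^{C\beta}w$ for $s\le\ell'$. Furthermore, $\phi_{\ell'}*w\le C_3w$. If $|k|>2\rho$, then $|k-k'|\ge R\sqrt{\ell'}$, and so $w(k)\le e^{-\beta R/2}e^{-2|k-k'|}$ as soon as $\beta R^3\ge4$. Testing \eqref{E4.6} against $w$, we get
\[
(1-6/R)\,e^{-C\beta}\,m_{j+1}\le\big((1-\kappa)e^{C\beta}+\kappa/4\big)\,m_j+Ce^{-\beta R/2}.
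\]
Choose $\beta$ to be a small multiple of $\kappa$, and then $R$ large. This gives $m_{j+1}\le(1-\kappa/2)m_j+Ce^{-\beta R/2}$. As $m_0\le C$, we conclude that $m_{j_*}\le Ce^{-cR}$, with constants depending on $\gamma_0$. Since $\phi_{\ell'}(\cdot-k')\le R^6w$, Markov's inequality yields
\[
\P\big[\Omega_2\cap\big\{\phi_{\ell'}*u_{T'-\ell'}(k')>\tfrac12R^{-200}\big\}\big]\le CR^{206}e^{-cR}.
\]
Together with \eqref{E4.3}, \eqref{E4.4} and \eqref{E4.5}, this proves (a).
\end{proof}

\subsection{Iteration down to the lattice scale}
We may assume that $R_*$ is so large that $\prod_{j\ge0}\big(1-R_*^{-2^{j-1}}\big)\ge1/2$.

\begin{proposition}\label{P4.4}
Let $R\ge R_*$ and $\ell\ge h^2$, and let $X_0$ be $(R,\ell)$-dilute at $k_0$ with level $V$. Then, with probability at least $1-CR^{-4}$,
\[
u\le(h^2/\ell)^{1/24}\,v\quad\text{and}\quad v\ge V/2\qquad\text{on }\cN:=\cN((\ell,k_0);R,\ell).
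\]
\end{proposition}
\begin{proof}
Let $R_j=R^{2^j}$ and $\ell_j=(R/R_j)^6\,\ell$, so that $R_{j+1}=R_j^2$ and $\ell_{j+1}=R_j^{-6}\ell_j$. Let $J$ be the last index with $\ell_J\ge h^2$. Put $Z_0=\{(\ell,k_0)\}$. For $1\le j\le J$, choose $Z_j\subset\cN$ such that the sets $\cN(z;R_j,\ell_j)$, $z\in Z_j$, cover $\cN$ and
\[
\#Z_j\le CR_j^6\,(\ell/\ell_j)^2\le CR_j^{18}.
\]
Call $(T,k)\in Z_j$ good if $X_{T-\ell_j}$ is $(R_j,\ell_j)$-dilute at $k$ with level at least $V\prod_{i<j}(1-R_i^{-1/2})$. The point of $Z_0$ is good.

For each $z'\in Z_{j+1}$, fix a parent $z\in Z_j$ with $z'\in\cN(z;R_j,\ell_j)$. By the Markov property and Lemma~\ref{L4.3}(a), the probability that $z$ is good and $z'$ is not is at most $R_j^{-40}$. Similarly, for $z\in Z_J$, the probability that $z$ is good and the conclusion of Lemma~\ref{L4.3}(b) fails on $\cN(z;R_J,\ell_J)$ is at most $R_J^{-40}$. The union of all these events has probability at most $C\sum_jR_j^{36-40}\le CR^{-4}$.

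Outside this union, $u\le R_J^{-1/2}v$ and $v\ge V/2$ on $\cN$. Finally, $R_J^{12}=R_{J+1}^6\ge\ell/\ell_{J+1}>\ell/h^2$.
\end{proof}

\section{Proofs of Theorems~\ref{T1} and \ref{T2}}\label{S5}
We combine the last two sections into one estimate, which also covers the infinite rate. Put $\delta=\alpha/120$.

\begin{proposition}\label{P5.1}
Let $\gamma_0\in(0,1]$ and $\gamma\in[\gamma_0,\infty]$. Let $X_0\ne0$ be bounded, and $E$-valued if $\gamma=\infty$. For $h\le r\le\sqrt T$ and $k\in\Z_h$, put
\[
\theta=\frac r{\sqrt T},\qquad\chi=\frac{\phi_T*n_0(k)}{\cS_Tn_0(k)} .
\]
With probability at least $1-C(\gamma_0)\,\chi\,\theta^{\delta\gamma_0}$, there is $i\in\{1,2\}$ such that
\begin{equation}\label{E5.1}
X_{3-i}\le(h/r)^{1/12}X_i\quad\text{and}\quad X_i\ge\theta\,\cS_Tn_0(k)\qquad\text{on }Q_r(T,k)\cap(\R\times\Z_h).
\end{equation}
\end{proposition}
\begin{proof}
First let $\gamma<\infty$, and assume that $\cS_Tn_0(k)=1$. Since $\chi\ge c$, we may assume that $\theta$ is small, depending on $\gamma_0$. Let $R=\theta^{-\alpha\gamma_0/60}\geq R_*$, and choose $j$ with $\ell:=2^{-j}T\in[\theta T,2\theta T)$. Then $\ell\ge r^2/\theta\geq h^2$. By Lemma~\ref{L2.1}, Proposition~\ref{P3.1} and Markov's inequality, outside an event of probability $C\chi R^{-1/2}$ we have
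\[
U^j+V^j\ge2R^{-1/2},\qquad\bar u^j+\bar v^j\le R^{1/2},\qquad\sqrt{\bar u^jV^j}+\sqrt{U^j\bar v^j}\le R^{-51}.
\]
If $V^j\ge U^j$, then $V^j\ge R^{-1/2}$, and $X_{T-\ell}$ is $(R,\ell)$-dilute at $k$ with level $V^j$. Otherwise the same holds with the types interchanged. Now apply Proposition~\ref{P4.4} at time $T-\ell$. We have $R^{-2}\sqrt\ell\ge r$, so $\cN((T,k);R,\ell)$ contains the set in \eqref{E5.1}. Furthermore, $R^{-1/2}/2\ge\theta$ and $h^2/\ell\le(h/r)^2$. This proves the claim for finite $\gamma$.

The bound is uniform in $\gamma\ge\gamma_0$. A right-continuous path satisfies \eqref{E5.1} if it does so at almost every time. Hence the event is closed in the Meyer--Zheng topology, and the case $\gamma=\infty$ follows from the portmanteau theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Part (a) follows from Proposition~\ref{P5.1} with $h=\gamma_0=1$, since $\chi\le CM^2$. It implies the lower bound in (b).

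For the upper bound, we rescale time $t$ to time $1$, so that $h=t^{-1/2}$. Fix a smooth $f$ with $\1_{B(0,1/2)}\le f\le\1_{B(0,1)}$, and put $f_R=R^{-2}f(\cdot/R)$ for $R\ge1$. By assumption, there is $c_0>0$ such that $\la X_{i,0},f_R\ra\ge2c_0$ for all $R\geq 1$ and all large $t$. In the rest of this proof, constants may depend on $M$ and $c_0$.

Consider first a finite rate $\gamma$. The drift of $\la X_{i,s},f_R\ra$ has expected total variation at most $CR^{-2}$ on $[0,2]$. Cover $B(0,R)\cap\Z_h$ by at most $CR^2$ unit discs with centres $k\in\Z_h$. By \eqref{A2}, the square variation of $\la X_{i,s},f_R\ra$ at time $2$ is at most $CR^{-4}\sum_kA^{(k)}_3$, where $A^{(k)}$ is the clock in \eqref{E2.1} for $T=3$ and the centre $k$. By Lemma~\ref{L2.1} and subadditivity, this square variation has $(3/4)$th moment at most $CR^{-3}R^2$. The Burkholder--Davis--Gundy inequality gives
\[
\P\big[\la X_{i,s},f_R\ra\ge c_0\text{ for all }s<2\text{ and }i=1,2\big]\ge1-C/R,
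\]
uniformly in $\gamma$. This event is again closed, so the bound holds for the IMUB. On the event, $\varrho_t\le R\sqrt t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\gamma_0=\gamma\wedge1$, and let $z=(T,x)$ vary in a compact subset of $(0,\infty)\times\R^2$. Constants may now depend on this set, on $\gamma_0$ and on the sequence of initial states. For small $r$, apply Proposition~\ref{P5.1} to $X^m$, with radius $2r$ and a lattice point nearest to $x$. By our assumptions and \eqref{A2}, $\cS_Tn^m_0(k)\ge c$ and $\chi\le C$ for large $m$.

Let $f\ge0$ be continuous and positive exactly on $Q_r(z)$. On the event \eqref{E5.1}, we have $\Xi^m_{3-i}(f)\le(h_m/r)^{1/12}\,\Xi^m_i(f)$, and $\Xi^m_i(f)$ is bounded below by a positive constant independent of $m$. By the portmanteau theorem,
\begin{equation}\label{E5.2}
\P\big[\text{exactly one of }G_1,G_2\text{ meets }Q_r(z)\big]\ge1-Cr^{\delta\gamma_0}.
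\end{equation}
Letting $r\downarrow0$ shows that each fixed point lies almost surely in the closed set $G_1\cup G_2$. So this set is the whole space.

Cover the compact set by $O(r^{-4})$ cylinders of radius $r$. By \eqref{E5.2}, the expected number of those that meet $I$ is $O(r^{\delta\gamma_0-4})$. By Fatou's lemma, the parabolic Hausdorff measure of $I$ vanishes in every dimension larger than $4-\delta\gamma_0$. For $I_t$, use $O(r^{-2})$ cylinders centred at time $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C3}]
By Theorem~\ref{T2}, $I$ is Lebesgue null. Let $O$ be a cylinder with rational centre and radius, and with closure in $(0,\infty)\times\R^2$.

Suppose that $O\cap G_i=\emptyset$. Then $\cS_aX_{i,t}(x)$ tends to zero faster than any power of $a$, uniformly on compact subsets of $O$, while $\cS_aX_{3-i,t}=O(1/a)$. Hence $L(O)=0$. This shows that $\supp L\subset I$.

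On the event $\{L(O)=0\}$, the martingales \eqref{E1.4} with $f$ supported in the base of $O$ are constant on the time interval of $O$. Using countably many $f$, we see that $\Xi_1$ and $\Xi_2$ solve the heat equation in $O$ in the sense of distributions. Hence they have smooth densities there. If neither density vanished identically, then by the strong maximum principle both would be positive near the top of $O$. This is impossible since $I$ is null. Thus $O\cap I=\emptyset$, and we get $I\subset\supp L$.
\end{proof}

\section{Proof of Theorem~\ref{T4}}\label{S6}
In this section, $X$ is the planar process. By scaling and homogeneity, we may assume that $t=1$ and that the initial densities are at most $1$. For $s<1$, let
\[
(U_s(x),V_s(x))=\cS_{1-s}X_s(x),\qquad N_s=U_s+V_s,\qquad K_s(dx)=U_s(x)V_s(x)\,dx .
\]
For $\ve\in[0,1]$, define $K^\ve_s$ like $K_s$, with $\cS_{1+\ve-s}$ in place of $\cS_{1-s}$.

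We will show that $N_{1-r^2}(x)=r^{-\gamma/8+o(1)}$ for $K$-almost all $x$. The exponent comes from the function
\[
H(U,V)=\tfrac12\Im(z^2\log z)+\tfrac\pi4V^2,\qquad z=U+\mathrm iV=|z|e^{\mathrm i\vartheta},
\]
which satisfies $\Delta H=\pi/2$. Note that $H=UV\log|z|+|z|^2\big(\frac\vartheta2\cos2\vartheta+\frac\pi4\sin^2\vartheta\big)$, and that the last bracket vanishes at $\vartheta=0$ and at $\vartheta=\pi/2$. Therefore
\begin{equation}\label{E6.1}
|H(U,V)-UV\log(U+V)|\le C\,UV .
\end{equation}
Write $H_s(x)=H(U_s(x),V_s(x))$. For $r\le1/2$, and with $\eta$ from Lemma~\ref{L2.2}, let
\[
\Gamma_r(x)=\sup_{1-2r^2\le s\le1-r^2}r^{-2}\big\la X_{1,s}+X_{2,s},\,e^{-\eta|\cdot-x|/r}\big\ra .
\]
For $|y-x|\le3r$ and $s=1-r^2$, we have
\begin{equation}\label{E6.2}
\Gamma_r(y)+N_s(y)+r|\nabla U_s(y)|+r|\nabla V_s(y)|\le C\,\Gamma_r(x).
\end{equation}

\subsection{Estimates inherited from the lattice}
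\begin{lemma}\label{L6.1}
\textbf{(i)} For each $x$, the process $U_s(x)V_s(x)$, $s<1$, is a martingale. For bounded continuous $f_1,f_2\ge0$, we have $\E[\la X_{1,s},f_1\ra\la X_{2,s},f_2\ra]\le\|f_1\|_1\|f_2\|_1$.

\textbf{(ii)} For $f\in C_c(\R^2)$ and $s\le s'\le1$ with $s'<1+\ve$,
\[
\E\big[(K^\ve_{s'}(f)-K^\ve_s(f))^2\big]\le C\|f\|_2^2\,\sqrt{s'-s}.
\]

\textbf{(iii)} For all $x$, $r\le1/2$ and $1-r^2\le s<1$,
\[
\E[\Gamma_r(x)^2]\le C\log\frac1r,\qquad
\E\Big[\frac{K_s(B(x,2r))^2}{\Gamma_r(x)^2}\Big]\le Cr^4,\qquad
\E\Big[\frac{(UVN^2)_{1-r^2/4}(x)}{\Gamma_r(x)^2}\Big]\le C .
\]

\textbf{(iv)} For all $x$ and $s<s'<1$,
\[
\E\bigg[\,\Big|\E[H_{s'}(x)\,|\,\cF_s]-H_s(x)-\frac\gamma{16}\log\Big(\frac{1-s}{1-s'}\Big)U_s(x)V_s(x)\Big|\,\bigg]\le C .
\]
\end{lemma}
\begin{proof}
We argue for the lattice processes, with the same notation, and then let $h\to0$. By the local limit theorem, the block averages converge in law jointly with the processes. By It\^o's formula and Lemma~\ref{L2.2}(a), for $s+a\le3$,
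\begin{equation}\label{E6.3}
\E[\cS_an_s(k)^4]\le16+C\int_a^3p_{2b}(0)\,b^{-1/2}\,db\le Ca^{-1/2}.
\end{equation}
Upper bounds pass to the limit by Fatou's lemma. Identities pass to the limit by the uniform integrability that \eqref{E6.3} provides. In particular, (i) follows from \eqref{E1.3} and the Markov property.

(ii) On the lattice, $K^\ve_s(f)$ is a martingale. With $b=1+\ve-s$, its square variation grows at the rate
\begin{equation}\label{E6.4}
\gamma\big\la u_sv_s,\;(\cS_b(f\cS_bv_s))^2+(\cS_b(f\cS_bu_s))^2\big\ra\le\gamma\big\la u_sv_s,\;\cS_b\big(f^2(\cS_bn_s)^2\big)\big\ra .
\end{equation}
By Lemma~\ref{L2.2}(a), the mean of this rate is at most $Cb^{-1/2}\la f^2,1\ra$.

(iii) We translate $x$ to $0$ and rescale $r$ to $1$. The final time becomes $t_0+2=r^{-2}$, and $\Gamma_r(x)$ becomes the variable $\Gamma$ of Lemma~\ref{L2.2}(b). By \eqref{A4}, $\Gamma\le C\sup_{s\le t_0+1}\la N_s,e^{-\eta|\cdot|}\ra$. The inequalities of Doob and Minkowski give
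\[
\E[\Gamma^2]\le C\sup_k\E[N_{t_0+1}(k)^2]\le C+C\int_1^{r^{-2}}p_{2b}(0)\,db\le C\log(1/r).
\]
Next take a continuous $f$ with $\1_{B(0,2)}\le f\le\1_{B(0,3)}$. Then $K_{t_0+1}(f)\le C\Gamma^2$, and so
\[
\E[\Gamma^{-2}K_{t_0+1}(f)^2]\le C\,\E[K_{t_0+1}(f)]\le C.
\]
Since $\Gamma$ is $\cF_{t_0+1}$-measurable, \eqref{E6.4} and Lemma~\ref{L2.2}(b) show that later times add at most $C\int_0^1b^{-1/2}\,db$. This is the second bound. For the third, take the submartingale \eqref{E2.2} with $t=t_0+2$, $a=1$ and $k=l=0$. Then $\E[\Gamma^{-2}\Phi_{t-1/4}]\le\E[\Gamma^{-2}\Phi_t]\le C$. In the limit, use that $p_{1/4}\le5p_{5/4}$ on $\R^2$.

(iv) By It\^o's formula, $H_s-\frac\pi4A_s$ is a martingale on the lattice. By \eqref{E1.3} and the Markov property,
\[
\E[H_{s'}(x)\,|\,\cF_s]-H_s(x)=\frac{\pi\gamma}4\int_s^{s'}\big\la p_{1-t}(x-\cdot)^2,\;\cS_{t-s}X_{1,s}\,\cS_{t-s}X_{2,s}\big\ra\,dt .
\]
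For each $t>s$, the integrand is uniformly integrable by \eqref{E6.3}, and its mean is bounded uniformly in $t$ and $h$. Hence the identity holds for the planar process.

On $\R^2$, we have $p_b^2=(4\pi b)^{-1}p_{b/2}$. With $\ell=1-s$, the right hand side therefore equals
\[
\frac\gamma{16}\int_{1-s'}^{\ell}\frac{db}b\int p_{b/2}(x-y)\,\cS_{\ell-b}X_{1,s}(y)\,\cS_{\ell-b}X_{2,s}(y)\,dy .
\]
By (i), the product of the last two factors differs from $U_s(x)V_s(x)$ in $L^1(\P)$ by at most $2\|p_{\ell-b}(y-\cdot)-p_\ell(x-\cdot)\|_1$. The integral of this norm against $p_{b/2}(x-y)\,dy$ is at most $C\sqrt{b/\ell}$. As $\int_0^\ell\sqrt{b/\ell}\;db/b=2$, the claim follows.
\end{proof}

By (i) and (ii), $K_s(f)$ is an $L^2$-bounded martingale for each $f\in C_c(\R^2)$. Hence, as $s\uparrow1$, the measures $K_s$ converge vaguely almost surely to a measure $K$ with
\begin{equation}\label{E6.5}
\E[K(f)\,|\,\cF_s]=K_s(f).
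\end{equation}
For $s<1$, we have $K^\ve_s(f)\to K_s(f)$ as $\ve\downarrow0$. Since (ii) is uniform in $\ve$, we get $K_1^\ve(f)\to K(f)$ in probability. As in the proof of Corollary~\ref{C3}, $K$ is then carried by $\supp X_{1,1}\cap\supp X_{2,1}\subset I_1$. It remains to prove \eqref{E1.5}.

\subsection{Growth of the block averages at a typical collision point}
Fix a unit square $D$ with integer corners. Following Kahane and Peyri\`ere \cite{KP76}, we consider the measure $\Q(d\omega,dx)=\P(d\omega)\,K(\omega,dx)$ on $\Omega\times D$. Its mass is at most $1$. In this subsection, norms and conditional expectations written with $\Q$ refer to this measure. For $j\ge1$, let
\[
r_j=2^{-j},\qquad s_j=1-r_j^2,\qquad\Pi_j=U_{s_j}(x)V_{s_j}(x),\qquad\bar N_j=\Gamma_{r_j}(x),\qquad\xi_j=H_{s_j}(x)/\Pi_j .
\]
By \eqref{E6.5}, on $\mathcal G_j=\cF_{s_j}\otimes\mathcal B(D)$ the measure $\Q$ has density $\Pi_j$ with respect to $\P\otimes dx$. In particular, $\Pi_j>0$ holds $\Q$-almost everywhere.

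\begin{lemma}\label{L6.2}
As $j\to\infty$, we have $\bar N_j=r_j^{-\gamma/8+o(1)}$ and $\Pi_j=r_j^{-\gamma/4+o(1)}$, $\Q$-almost everywhere.
\end{lemma}
\begin{proof}
Let $\lambda\ge1$ and $j'\in\{j,j+1\}$. By Lemma~\ref{L6.1}(iii),
\[
\Q\big[\Pi_{j'}\le\bar N_j^2/\lambda\big]\le\frac1\lambda\int_D\E[\bar N_j^2]\,dx\le\frac{Cj}\lambda,\qquad
\Q\big[N_{s_{j+1}}(x)^2\ge\lambda\bar N_j^2\big]\le\frac C\lambda .
\]
Furthermore, $\Pi_{j'}\le N_{s_{j'}}(x)^2$, and $N_{s_j}(x)\le C\bar N_j$ by \eqref{E6.2}. With \eqref{E6.1}, we obtain
\begin{equation}\label{E6.6}
\big\|\log\Pi_{j'}-2\log\bar N_j\big\|_{L^2(\Q)}+\big\|\xi_{j'}-\log\bar N_j\big\|_{L^2(\Q)}\le C\log(2j).
\end{equation}
In particular, $\|\xi_{j+1}-\xi_j\|_{L^2(\Q)}\le C\log(2j)$. Let $\nu=\frac\gamma8\log2$. Lemma~\ref{L6.1}(iv) shows that
\begin{equation}\label{E6.7}
\big\|\Q[\xi_{j+m}-\xi_j\,|\,\mathcal G_j]-\nu m\big\|_{L^1(\Q)}\le C\qquad\text{for all }j,m\ge1 .
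\end{equation}
Split $\xi_{1+m^6}-\xi_1$ into $m^4$ increments over blocks of length $m^2$. After subtracting their conditional means, these increments are orthogonal, and each has $L^2$-norm at most $Cm^2\log(2m)$. With \eqref{E6.7}, we get
\[
\big\|\xi_{1+m^6}-\xi_1-\nu m^6\big\|_{L^1(\Q)}\le Cm^4\log(2m).
\]
After division by $m^6$, this is summable. Hence $\xi_{1+m^6}/m^6\to\nu$ almost everywhere.

The sum of $|\xi_{j+1}-\xi_j|$ over $m^6<j\le(m+1)^6$ has $L^2$-norm at most $Cm^5\log(2m)$. After division by $m^6$, this is square summable. Therefore $\xi_j/j\to\nu$ almost everywhere. In the same way, the two differences in \eqref{E6.6} are $o(j)$ almost everywhere, and the lemma follows.
\end{proof}

\subsection{The local dimension}
Let $D_j(x)$ be the dyadic square of side $r_j$ that contains $x$.

\textbf{Upper bound on the mass.} We sum over the $r_j^{-2}$ dyadic subsquares of $D$, whose centres we denote by $y$. By \eqref{E6.2}, Lemma~\ref{L6.1}(iii) and Fatou's lemma,
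\[
\int\frac{K(B(x,r_j))}{r_j^2\,\bar N_j^2}\,d\Q\le Cr_j^{-2}\sum_y\E\Big[\frac{K(B(y,2r_j))^2}{\Gamma_{r_j}(y)^2}\Big]\le C .
\]
By the Borel--Cantelli lemma and Lemma~\ref{L6.2}, $\Q$-almost everywhere we have, for large $j$,
\[
K(B(x,r_j))\le j^2r_j^2\,\bar N_j^2=r_j^{2-\gamma/4+o(1)} .
\]

\textbf{Lower bound on the mass.} Summing again over the subsquares gives
\[
\Q\big[K(D_j(x))\le j^{-2}K_{s_j}(D_j(x))\big]\le j^{-2}\,\E[K_{s_j}(D)]\le j^{-2}.
\]
So it is enough to bound $K_{s_j}(D_j(x))$ from below. Put $\lambda_j=\Pi_j/\bar N_j^2$. Then $\lambda_j\le C$, and $\lambda_j=r_j^{o(1)}$ by Lemma~\ref{L6.2}. By \eqref{E6.2}, both $U_{s_j}(x)$ and $V_{s_j}(x)$ are at least $c\lambda_j\bar N_j$. By the gradient bound in \eqref{E6.2}, this remains true on $B(x,c\lambda_jr_j)$, with a smaller $c$. Hence
\[
K_{s_j}(D_j(x))\ge c\,\lambda_j^4\,r_j^2\,\bar N_j^2=r_j^{2-\gamma/4+o(1)} .
\]

Since $D_j(x)\subset B(x,2r_j)$ and $D$ was arbitrary, \eqref{E1.5} follows. The mass distribution principle gives $\dim I_1\ge2-\gamma/4$ on $\{K\ne0\}$. The upper bound on $\dim I_1$ is Theorem~\ref{T2}. \qed

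\section*{Appendix A: Properties of the heat kernel}
\setcounter{equation}{0}\setcounter{theorem}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
We state the estimates at scale $1$. By scaling, they apply at every scale $\ell\ge h^2$.

\begin{lemma}
Let $h\le1$, $t\in[0,3]$ and $\lambda\in[0,2]$, and write $w_\lambda=e^{-\lambda|\cdot|}$. Then
\begin{gather}
p_t\le C(t\vee h^2)^{-1}w_2,\qquad\la p_t,1/w_2\ra\le C,\label{A1}\\
p_t(k)\ge c(R)>0\quad\text{for }t\ge1/4,\ |k|\le R,\label{A2}\\
|p_t(k-l)-p_1(k)|\le C(|t-1|+|l|)\,e^{|l|-|k|}\quad\text{for }t\ge1/2,\label{A3}\\
\CA w_\lambda\le Cw_\lambda,\qquad\la p_t,1/w_\lambda\ra\le e^{C\lambda},\qquad e^{-C\lambda}w_\lambda\le\cS_tw_\lambda\le e^{C\lambda}w_\lambda .\label{A4}
\end{gather}
Moreover, there is $C_1\ge1$, and for each $\ve>0$ there is $C_\ve$, such that
\begin{gather}
\cS_{1/2}\phi_{1/2}\le\tfrac14\phi_1+C_1p_1,\label{A5}\\
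p_1\le\ve\phi_1+C_\ve\,p_t(k-\cdot)\quad\text{for }t\ge1/4,\ |k|\le1.\label{A6}
\end{gather}
\end{lemma}
\begin{proof}
For $\theta\in\R^2$ with $|\theta|\le2$, Fourier inversion gives
\[
e^{\theta\cdot k}p_t(k)=\frac1{4\pi^2}\int_{[-\pi/h,\pi/h]^2}e^{-\mathrm i\xi\cdot k}\exp\Big(\frac t{h^2}\sum_{j=1}^2\big(\cosh(h\theta_j+\mathrm ih\xi_j)-1\big)\Big)\,d\xi .
\]
The modulus of the integrand is at most $Ce^{-2t|\xi|^2/\pi^2}$, and its value at $\xi=0$ is $\la p_t,e^{\theta\cdot}\ra$. This yields \eqref{A1}. A time derivative or a spatial difference quotient adds a factor of at most $C(1+|\xi|^2)$. Summing along a monotone lattice path then gives \eqref{A3}. As $h\to0$, the formula gives uniform convergence to the Gaussian kernel for $t$ in compact subsets of $(0,\infty)$. Together with strict positivity and continuity in $(t,h)$, this implies \eqref{A2}.

Since $|\cdot|$ is convex and $1$-Lipschitz, we have $w_\lambda(k+he)+w_\lambda(k-he)\le2\cosh(\lambda h)\,w_\lambda(k)$ for unit vectors $e$. This is the first claim in \eqref{A4}. The ratio $\cS_tw_\lambda/w_\lambda$ lies between $\la p_t,w_\lambda\ra$ and $\la p_t,1/w_\lambda\ra$, so the other claims follow from \eqref{A1} and Jensen's inequality.

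Finally, the left hand sides of \eqref{A5} and \eqref{A6} are at most $Cw_{\sqrt2}$. Outside a large disc, this is smaller than the required multiple of $\phi_1=w_1$. Inside the disc, use \eqref{A2}.
\end{proof}

\end{document}
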